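\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath, amssymb, amsthm, microtype}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Irrational Seshadri constants]{Weighted projective $3$-spaces with irrational Seshadri constants.}
\author{Claude}
\date{Autonomous unpublished manuscript}

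\begin{document}

\begin{abstract}
We prove that a weighted projective $3$-space blown up at a general point can have an irrational nef cone. For instance, the Seshadri constant of $\cO(1)$ at a general point of $\PP(14,47,175,200)$ is $\sqrt{6}/700$. In each dimension at least $3$, every real quadratic field is generated by the Seshadri constant of infinitely many weighted projective spaces. This settles in all higher dimensions a question that remains open for weighted projective planes.
\end{abstract}
\maketitle

\section{Introduction}

The ground field $k$ is algebraically closed and has characteristic $0$.

Let $X_\Delta$ be a projective toric variety of Picard number $1$ with an ample class $H$, and let $X$ be its blowup at a point $t_0$ of the torus, with exceptional divisor $E$. The goal of this article is to show that the nef cone of $X$ need not be rational, even when $X_\Delta$ is a weighted projective $3$-space. Recall that this cone is spanned by $H$ and $H-\eps(H)E$, where
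\[ \eps(H) = \inf_{\Gamma\ni t_0} \frac{H\cdot \Gamma}{\mult_{t_0}\Gamma} \]
is the Seshadri constant and $\Gamma$ runs over irreducible curves. If the Cox ring of $X$ is finitely generated, that is, if $X$ is a Mori Dream Space (MDS), then $\eps(H)$ is rational \cite{HuKeel}.

Goto, Nishida and Watanabe \cite{GNW} found the first weighted projective planes whose blowups are not MDS. Gonz\'alez and Karu gave many more \cite{GK1} and then extended their method to weighted projective $3$-spaces \cite{GK2}. In all of these examples a curve computes $\eps(H)$. The nef cone is therefore rational, and finite generation fails because a divisor on its boundary is not semiample.

Whether the cone itself can be irrational is one of the main open questions about these blowups. For planes it is tied to Nagata's conjecture and to the regularity of symbolic powers of monomial primes \cite{CutkoskyKurano}, and $\PP(9,10,13)$ is a well known candidate \cite{KuranoMatsuoka}. The closest result is due to Gonz\'alez Anaya, Gonz\'alez and Karu \cite{GGK}, who also discuss the question in detail. They construct toric surfaces of Picard number $1$ on which no curve computes $\eps(H)$, but the constant is still rational.

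Outside the toric setting, irrational one-point Seshadri constants on surfaces were found recently by Laface and Ugaglia \cite{LU}. Further examples appear in \cite{MMSZ} and, following the proof of Nagata's conjecture \cite{OpenAI}, in \cite{Rollenske}. These arguments deform a point or a surface, and their conclusions hold for a very general member of a family. The pair $(X_\Delta,t_0)$ offers no such parameter, since the torus acts transitively on the possible choices of $t_0$.

We answer the question in every dimension greater than $2$. The case of planes is not settled here (see Remark~\ref{rem-planes}). The proof has two parts. First, we choose the threefold $X_\Delta$ so that its Seshadri constant is computed by a surface, namely Cayley's cubic with one of its nodes at $t_0$. Cutkosky \cite{Cutkosky} used a surface in a similar way to obtain an irrational nef threshold for a curve in $\PP^3$. Second, we construct an irrational nef class on a blowup of the cubic as a limit of line classes under an infinite sequence of Cremona transformations. Nef classes are obtained as such limits in \cite{DionneRoth, LU}, and we borrow this idea from there. In our case the initial configuration of points is dictated by the cubic. We use a $2$-adic argument to show that it never degenerates along the sequence.

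\section{The main results.}

Our reference for toric varieties is \cite{Fulton}. Let $T$ be the $3$-dimensional torus with coordinates $\chi_1,\chi_2,\chi_3$ and identity $t_0$. A rational $3$-dimensional polytope $\Delta\subset\RR^3$ defines a toric variety $X_\Delta\supset T$ and an ample $\QQ$-divisor class $H$. We write $H$ also for its pullback to $X=\Bl_{t_0}X_\Delta$.

Let $\Gamma\subset T$ be an irreducible curve. A point $P$ of its smooth projective model gives a linear function $\nu_P$ on $\RR^3$, with $\nu_P(m)=\ord_P\chi^m$ for $m\in\ZZ^3$. For a polytope $\Delta\subset\RR^3$ of any dimension, put
\[ \deg_\Delta\Gamma = -\sum_P \min_{m\in\Delta}\nu_P(m). \]
This number is monotone in $\Delta$ and scales linearly with $\Delta$. It is unchanged by translations of $\Delta$ because $\sum_P\nu_P=0$. For a lattice polytope it is the degree of the pullback of $\cO(1)$ under the map given by the monomials at the vertices. For a rational $3$-dimensional polytope it is the intersection number of $H$ with the closure of $\Gamma$.

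Throughout the article we fix an odd integer $n\geq 3$ and set
\[ n=2r+1, \qquad \omega=\sqrt{n^2-1}. \]
The number $\omega$ is irrational.

\subsection{The cubic surface.}

Let $S\subset T$ be the surface defined by
\[ F=\chi_1\chi_2\chi_3-\chi_1-\chi_2-\chi_3+2. \]
It has an ordinary double point at $t_0$. Let $\Theta$ be the triangle with vertices
\[ A=(n-1,0,0),\qquad B=(0,0,n-1),\qquad C=(n,n,n+1). \]

\begin{theorem}\label{thm-2D}
Every irreducible curve $\Gamma\subset S$ satisfies
\[ \deg_\Theta\Gamma\geq \omega\cdot\mult_{t_0}\Gamma. \]
\end{theorem}

\subsection{Varieties of dimension $3$ and higher.}

We consider tetrahedra with base $\Theta$. Define four affine functions of $m\in\RR^3$:
\begin{align*}
\lambda_0&=-nm_1+(n+2)m_2-nm_3+n(n-1),\\
\lambda_1&=m_1+m_3-(n-1),\\
\lambda_2&=(n+2)m_1-nm_2-nm_3+n(n-1),\\
\lambda_3&=-m_1-m_2+m_3+(n-1).
\end{align*}
They satisfy
\[ (2n+1)\lambda_0+2(n^2-1)\lambda_1+(n+2)\lambda_2+(n+1)(n+2)\lambda_3=2(n^2-1)(n+2). \]
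Thus the inequalities $\lambda_i\geq 0$ define a tetrahedron $\Delta_0$, and its facet $\lambda_0=0$ is $\Theta$. We call $\lambda_0(V)$ the height of a point $V$.

\begin{theorem}\label{thm-3D}
Let $\Delta$ be a tetrahedron with base $\Theta$ and rational apex $V$. Suppose that
\begin{enumerate}
\item $V$ lies in $\Delta_0$;
\item the height of $V$ is at least $(n+1)\omega$.
\end{enumerate}
Then $\eps(H)=\omega$. In particular, the nef cone of $X=\Bl_{t_0}X_\Delta$ is irrational and $X$ is not a MDS.

Moreover, the effective cone of $X$ is spanned by $E$ and the strict transform $\tilde S$ of $S$, and all other prime divisors on $X$ are nef.
\end{theorem}

The points $V$ allowed in the theorem fill a set with nonempty interior. Indeed, the apex of $\Delta_0$ has height
\begin{equation}\label{eq-height}
\frac{2(n^2-1)(n+2)}{2n+1}>(n+1)\omega,
\end{equation}
where the inequality reduces after squaring to $4n^2-5n-17>0$. This freedom lets us arrange that $X_\Delta$ is a weighted projective space.

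\begin{theorem}\label{thm-proj}
Let $i>j\geq 0$ be coprime integers and let $v\geq 1$ be an integer. Put $e=(n+2)i-nj$ and $f=(2n+2)v+1$, and define
\[ a=\big((4n+2)v+3\big)i-(2v+1)j,\quad b=2(n-1)f,\quad c=2e,\quad d=ef. \]
Suppose that
\begin{enumerate}
\item $\gcd(e,(n-1)f)=1$;
\item $4(n-1)d^2\geq (n+1)^3a^2$.
\end{enumerate}
Then the Seshadri constant of $\PP(a,b,c,d)$ at $t_0$ is
\[ \eps(\cO(1))=\frac{\sqrt{n^2-1}}{2(n-1)d}. \]
\end{theorem}

\begin{example}
Take $n=5$ and $(i,j,v)=(1,0,2)$. Then $e=7$, $f=25$, and condition (2) reads $490000\geq 477144$. We get $\PP(47,200,14,175)$ with Seshadri constant $\sqrt6/700$. In homogeneous coordinates $x,y,z,w$ of these weights, $S$ is the surface of degree $564$ with equation
\[ x^{12}+yz^{26}+yzw^2=x^2y^2z^5+2x^5z^{11}w. \]
\end{example}

\begin{example}
Take $n=3$ and $(i,j)=(1,0)$. The two conditions hold when $v\geq 9$ and $v\not\equiv 3\pmod 5$. For such $v$, the space $\PP(14v+3,32v+4,10,40v+5)$ has Seshadri constant $\sqrt2/(80v+10)$.
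\end{example}

Some cases with small weights are collected in Table~\ref{tab}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline\hline
$\PP(a,b,c,d)$ & $n$ & $(i,j,v)$ & $\eps(\cO(1))$\\
\hline
$\PP(129,292,10,365)$ & $3$ & $(1,0,9)$ & $\sqrt{2}/730$\\
$\PP(47,200,14,175)$ & $5$ & $(1,0,2)$ & $\sqrt{6}/700$\\
$\PP(41,336,22,231)$ & $9$ & $(1,0,1)$ & $\sqrt{5}/924$\\
$\PP(49,500,26,325)$ & $11$ & $(1,0,1)$ & $\sqrt{30}/3250$\\
$\PP(65,924,34,561)$ & $15$ & $(1,0,1)$ & $\sqrt{14}/3927$\\
\hline
\end{tabular}
\\[2ex]
\caption{Irrational Seshadri constants given by Theorem~\ref{thm-proj}.}\label{tab}
\end{table}

\begin{corollary}\label{cor-fields}
Fix a real quadratic field and an integer $N\geq 3$. There are infinitely many weighted projective spaces of dimension $N$ whose Seshadri constant $\eps(\cO(1))$ at a point of the torus generates this field.
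\end{corollary}

The theorem also produces explicit finite sets of points with irrational asymptotic regularity.

\begin{corollary}\label{cor-reg}
Let $a,b,c,d$ be as in Theorem~\ref{thm-proj}. Let $I$ be the homogeneous ideal of the set of points $(\zeta_0:\zeta_1:\zeta_2:\zeta_3)\in\PP^3$ with $\zeta_0^a=\zeta_1^b=\zeta_2^c=\zeta_3^d=1$. Then the symbolic powers of $I$ satisfy
\[ \lim_{m\to\infty}\frac{\reg I^{(m)}}{m}=\frac{2(n-1)d}{\sqrt{n^2-1}}. \]
\end{corollary}

\section{Proof of Theorem~\ref{thm-2D}}

We place a smooth model of $S$ in a family of surfaces $Y(\rho,\sigma)$, where $\rho,\sigma\in k$ and $\sigma\neq 0$. Strict transforms of curves keep their names.

In $\PP^2$ with affine coordinates $x,y$, consider the lines
\begin{alignat*}{3}
L_1&: x=0, &\qquad L_2&: x=1, &\qquad L_3&: x+y=1,\\
T_1&: y=0, &\qquad T_2&: y=1+(\rho-1)x, &\qquad T_3&: \text{the line at infinity},
\end{alignat*}
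and the points
\begin{alignat*}{3}
p_1&=L_2\cap L_3=(1,0), &\qquad p_2&=L_1\cap L_3=(0,1), &\qquad p_3&=L_1\cap L_2,\\
q_0&=T_1\cap T_3, &\qquad q_1&=T_1\cap L_1=(0,0), &\qquad q_2&=(1,\sigma)\in L_2.
\end{alignat*}
Note that $p_i\in T_i$. The surface $Y(\rho,\sigma)$ is built in two steps.
\begin{enumerate}
\item For $i=1,2,3$, blow up $p_i$, with exceptional curve $R_i$, and then blow up $R_i\cap T_i$. Call the result $W(\rho)$.
\item Blow up $q_0$. For $i=1,2$, blow up $r+1$ consecutive infinitely near points of $L_i$, beginning with $q_i$, and then the point where the last two exceptional curves meet. The result is $Y(\rho,\sigma)$.
\end{enumerate}
We identify the Picard groups of all the surfaces $Y(\rho,\sigma)$ using the line class $\ell$ and the total exceptional classes.

Let $a_i$ be the sum of the two total exceptional classes over $p_i$, and let $b_0$ be the class over $q_0$. For $i=1,2$, let $b_i$ be the combination of the $r+2$ total exceptional classes over $q_i$ with coefficients $2,\ldots,2,1,1$. If $u$ is a local equation of $L_i$ and $u,u'$ are local coordinates at $q_i$, then the ideal $(u^2,u'^n)$ pulls back to $\cO(-b_i)$. We have $b_i^2=-2n$ and $b_i\cdot L_i=n$. The class $b_i$ has degree $2$ on any other line through $q_i$, and degree $0$ on every exceptional curve over $q_i$ except the last. Define
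\begin{align*}
\alpha&=2\ell-a_1-a_2-a_3,\\
\beta&=(n+1)\ell-a_3-(n-1)b_0-b_1-b_2.
\end{align*}
Then
\begin{equation}\label{eq-roots}
\alpha^2=\beta^2=-2,\qquad \alpha\cdot\beta=2n.
\end{equation}
Let $s_\alpha(D)=D+(D\cdot\alpha)\alpha$ and $s_\beta(D)=D+(D\cdot\beta)\beta$ be the two reflections. We will realize both of them by isomorphisms between members of the family.

We first describe $W(\rho)$ for $\rho\neq 0,1$. No three of the six points blown up in step (1) lie on a line. The only irreducible conic that can contain all six is $y=(x-1)^2$, and it does so exactly when $\rho=-1$. Hence $W(\rho)$ is a weak del Pezzo surface of degree $3$. Its $(-2)$-curves are $R_1,R_2,R_3$, together with this conic, of class $\alpha$, when $\rho=-1$. The anticanonical map of such a surface is the minimal resolution of a normal cubic surface \cite[Chapter 8]{Dolgachev}.

Write $l=x+y-1$ and $\tau=y-1-(\rho-1)x$. The cubics
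\[ u_1=yx^2,\quad u_2=\tau(x-1)^2,\quad u_3=l^2,\quad u_4=y\tau,\quad u_5=x(x-1)l \]
pass through the six points. (The polynomials of degree $2$ are homogenized to degree $3$.) The first four are linearly independent, so they span the anticanonical system. There are two identities
\begin{equation}\label{eq-cubic}
-\rho u_1+u_2+u_3-u_4+(\rho-1)u_5=0,\qquad u_1u_2u_3=u_4u_5^2,
\end{equation}
and these are the equations of the cubic surface.

\begin{lemma}\label{lem-alpha}
If $\rho\neq 0,\pm1$, then there is an isomorphism
\[ Y(\rho,\sigma)\to Y(\rho^{-1},\sigma\rho^{-2}) \]
that acts as $s_\alpha$ on the Picard group.
\end{lemma}

\begin{proof}
In the coordinates $(v_1,\ldots,v_5)=(-\rho u_1,u_2,u_3,-u_4,(\rho-1)u_5)$, equations \eqref{eq-cubic} become
\[ v_1+\cdots+v_5=0,\qquad (\rho+\rho^{-1}-2)\,v_1v_2v_3=v_4v_5^2. \]
Thus $W(\rho)$ and $W(\rho^{-1})$ are minimal resolutions of the same surface, which gives an isomorphism between them. On both, $T_i$ maps onto the line $v_i=v_4=0$ and $L_i$ onto the line $v_i=v_5=0$. So the isomorphism preserves each $T_i$ and each $L_i$. It also preserves $R_i$, the only $(-2)$-curve that meets both $L_j$ with $j\neq i$.

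The six classes $T_i,R_i$ span $\alpha^\perp$ in $\Pic(W(\rho))_\QQ$, so the action on this group is either $s_\alpha$ or the identity. If it were the identity, the isomorphism would descend to an automorphism of $\PP^2$ preserving $L_1,L_2,L_3,T_1,T_3$. Such an automorphism is trivial. The two lines $T_2$ would then coincide, contrary to $\rho\neq\rho^{-1}$.

The points $q_0$ and $q_1$ are intersections of preserved curves. On $L_2$ we have $v_3/v_1=-y/\rho$, so the point $(1,\sigma)$ is sent to $(1,\sigma\rho^{-2})$. Hence the isomorphism lifts through the blowups of step (2) and matches their exceptional classes.
\end{proof}

\begin{lemma}\label{lem-beta}
If $\sigma\neq 1$, then there is an isomorphism
\[ Y(\rho,\sigma)\to Y\big(2-\rho-4(1-\sigma)^{r+1},\sigma\big) \]
that acts as $s_\beta$ on the Picard group.
\end{lemma}

\begin{proof}
We contract $Y(\rho,\sigma)$ to a weak del Pezzo surface $Z$ of degree $2$ and use its Geiser involution.

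Put $\xi=x/(x-1)$ and $\eta=y/(y-\sigma)$. These coordinates identify the blowup of $\PP^2$ at $p_3$ and $q_0$ with the blowup of $\PP^1\times\PP^1$ at $(1,1)$. The exceptional curve of the latter is $T_3$, and $R_3$ is the curve $\eta=1$. The toric boundary of $\PP^1\times\PP^1$ consists of $L_1$, $L_2$, $T_1$ and the line $M: y=\sigma$. All blowups over $q_1,q_2,p_1$ are toric. Recording a toric curve by $(\ord\xi,\ord\eta)$, they add the rays
\[ (1,1),\ldots,(r+1,1),(2r+1,2) \]
over $q_1$, the negatives of these over $q_2$, and $(-1,1),(-1,2)$ over $p_1$.

Now change coordinates to $z=\xi\eta^{-r}$ and $w=y/\sigma$, so that $\eta=w/(w-1)$. They define another $\PP^1\times\PP^1$, with rays $\pm(1,0),\pm(r,1)$. Blow up its three points
\[ (z,w)=(0,0),\ (\infty,1),\ (1,\infty), \]
and then the point of each exceptional curve in the direction $w=\text{const}$. Call the result $Z$. Over the first two points we have added the rays $\pm(r+1,1)$ and $\pm(2r+1,2)$. Over the third we have performed the same two blowups as in $Y(\rho,\sigma)$. Therefore $Y(\rho,\sigma)$ is obtained from $Z$ by
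\begin{itemize}
\item blowing up nodes of the toric boundary over the points $L_2\cap\{w=0\}$ and $L_1\cap\{w=1\}$;
\item blowing up $p_2$ and the direction of $T_2$ at $p_2$.
\end{itemize}
Here $L_1=\{z=0\}$ and $L_2=\{z=\infty\}$. The point $p_2$ is $(z,w)=(0,1/\sigma)$, and it is distinct from the other centers because $\sigma\neq 0,1$.

Regard
\[ g_0=w,\qquad g_1=z^2(w-1),\qquad g_2=(z-1)^2w(w-1) \]
as forms of bidegree $(2,2)$. Their base scheme is the set of six points blown up in $Z$. Hence they define an anticanonical morphism $Z\to\PP^2$ of degree $2$, and $Z$ is the minimal resolution of a normal double plane. The covering involution fixes the singular points of the double plane and lifts to an automorphism $\iota$ of $Z$.

The curves $w=0,1,\infty$ and the three first exceptional curves are six disjoint $(-2)$-curves on $Z$. Each of them is a component of the divisor of some $g_i$. The only other components of the divisors of $g_0,g_1,g_2$ are the $(-1)$-curves $L_2$, $L_1$, $\{z=1\}$, respectively. Any further contracted curve has degree $0$ on these divisors and so is disjoint from them. It follows that each of the six curves is the whole fiber over a singular point. Thus $\iota$ preserves each of them, and it also preserves $L_1$ and $L_2$. Consequently $\iota$ lifts through the blowups of nodes and preserves every new exceptional curve.

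The function $g=g_2/g_0=(z-1)^2(w-1)$ is invariant and restricts to $w-1$ on $L_1$, so $\iota$ fixes $L_1$ pointwise. At $p_2$ the functions $z,g$ give local coordinates. The differential of $\iota$ at a fixed point is nontrivial, so it changes the sign of $dz$. In the direction of $T_2$ at $p_2$ we have $dz=-(1-\sigma)^r dx$ and $dw=\sigma^{-1}(\rho-1)dx$, and hence
\[ \frac{dg}{dz}=\frac{dw}{dz}-2(w-1)=-\frac{\rho-1+2(1-\sigma)^{r+1}}{\sigma(1-\sigma)^r}. \]
Changing the sign of this slope replaces $\rho$ with $2-\rho-4(1-\sigma)^{r+1}$. This gives the isomorphism in the statement.

The isomorphism fixes the classes of $L_1$, of the six $(-2)$-curves of $Z$, and of the curves contracted by $Y(\rho,\sigma)\to Z$. As $Z$ has Picard number $8$, these classes span a hyperplane. In terms of the plane, the curves in question are $L_1,T_1,T_3,M,R_3$, the exceptional curves over $p_1$ and $p_2$, and the exceptional curves over $q_1$ and $q_2$ other than the last ones. All of them are orthogonal to $\beta$. The action on the Picard group is therefore $s_\beta$ or the identity. In the second case $\iota$ would descend to an automorphism of $\PP^1\times\PP^1$ that preserves both rulings and fixes $(0,0)$, $(\infty,1)$ and $(1,\infty)$. This would make $\iota$ trivial, which it is not.
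\end{proof}

From now on let $Y=Y(-1,-1)$ and put
\begin{align*}
H_Y&=n\alpha+\beta\\
&=(3n+1)\ell-na_1-na_2-(n+1)a_3-(n-1)b_0-b_1-b_2.
\end{align*}

\begin{lemma}\label{lem-nef}
The class $H_Y-\omega\alpha$ is nef on $Y$.
\end{lemma}

\begin{proof}
Starting from $Y$, apply Lemma~\ref{lem-beta} and Lemma~\ref{lem-alpha} alternately, in this order. Lemma~\ref{lem-orbit} in the next section shows that their hypotheses hold at every step. Pulling back the line class from the surface reached after $2m$ steps, we find that $(s_\beta s_\alpha)^m\ell$ is nef on $Y$ for all $m\geq 0$.

Let $D_\pm=H_Y\pm\omega\alpha=\beta+(n\pm\omega)\alpha$. Using \eqref{eq-roots} and $(n+\omega)(n-\omega)=1$, we compute
\[ D_\pm^2=0,\qquad D_+\cdot D_-=4\omega^2,\qquad s_\beta s_\alpha(D_\pm)=(n\mp\omega)^2D_\pm. \]
The map $s_\beta s_\alpha$ is the identity on the orthogonal complement of $\alpha$ and $\beta$. Hence
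\[ \lim_{m\to\infty}\frac{(s_\beta s_\alpha)^m\ell}{(n+\omega)^{2m}}=\frac{\ell\cdot D_+}{4\omega^2}\,D_-. \]
Since $\ell\cdot D_+=3n+1+2\omega>0$, the class $D_-$ is nef.
\end{proof}

It remains to relate $Y$ to $S$. For $\rho=-1$, the substitution $\chi_i=u_i/u_5$, $i=1,2,3$, identifies $S$ with the open subset of the cubic \eqref{eq-cubic} on which no coordinate vanishes. On the conic $y=(x-1)^2$ every $u_i$ equals $x^2(x-1)^2$. So this conic, whose class is $\alpha$, is the exceptional curve over the node $t_0$, and the maximal ideal of $t_0$ pulls back to its ideal sheaf. If $\tilde\Gamma\subset Y$ is the strict transform of an irreducible curve $\Gamma\subset S$, we get
\begin{equation}\label{eq-mult}
\mult_{t_0}\Gamma=\alpha\cdot\tilde\Gamma.
\end{equation}

Now $\tau=y+2x-1$, and the line $T_2$ passes through $q_2=(1,-1)$. Multiplying the monomials $\chi^A,\chi^B,\chi^C$ by $x^{n+1}(x-1)^{n+1}l^{n-1}$ gives the polynomials
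\[ y^{n-1}x^{2n}(x-1)^2,\qquad l^{2n-2}x^2(x-1)^2,\qquad y^n\tau^n. \]
As forms of degree $3n+1$, they have divisors
\begin{align*}
D_A&=(n-1)T_1+2nL_1+2L_2,\\
D_B&=(n-1)T_3+2L_1+2L_2+(2n-2)L_3,\\
D_C&=nT_1+nT_2+(n+1)T_3.
\end{align*}
Their common points are the $p_i$ and the $q_i$. We compute the pullback of the base ideal to $Y$.
\begin{itemize}
\item At $q_0$ the divisors $D_A$ and $D_B$ are $(n-1)T_1$ and $(n-1)T_3$, and $D_C$ has higher multiplicity. The pullback is $\cO(-(n-1)b_0)$.
\item At $q_1$ and $q_2$ the base ideal is $(x^2,y^n)$ and $((x-1)^2,\tau^n)$, respectively. The pullbacks are $\cO(-b_1)$ and $\cO(-b_2)$.
\item At $p_i$, let $J_i$ be generated by the equation of $T_i$ and the square of the maximal ideal, so that $J_i$ pulls back to $\cO(-a_i)$. Put $(N_1,N_2,N_3)=(n,n,n+1)$. All three forms lie in $J_i^{N_i}$. Near $p_i$ we have $D_C=N_iT_i$, while one of $D_A,D_B$ is a sum of $2N_i$ lines through $p_i$ transverse to $T_i$. After subtracting $N_ia_i$, the pullbacks of these two divisors are disjoint over $p_i$. So the pullback is $\cO(-N_ia_i)$.
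\end{itemize}
Thus the three monomials define a base point free linear system of class $H_Y$ on $Y$, and $\deg_\Theta\Gamma=H_Y\cdot\tilde\Gamma$. Together with \eqref{eq-mult} and Lemma~\ref{lem-nef}, this proves Theorem~\ref{thm-2D}.

\begin{remark}\label{rem-planes}
Isomorphisms preserve the canonical class, so any nef class obtained as an expanding eigenvector in the manner of Lemma~\ref{lem-nef} is orthogonal to it. On a weighted projective plane blown up at $t_0$, the orthogonal complement of the canonical class is a rational line. The method therefore cannot be applied directly to planes.
\end{remark}

\section{A non-periodic orbit.}

Here we justify the claim, used in Lemma~\ref{lem-nef}, that the two isomorphisms can be applied indefinitely. They change the parameters by the involutions
\[ \phi(\rho,\sigma)=(\rho^{-1},\sigma\rho^{-2}),\qquad \psi(\rho,\sigma)=\big(2-\rho-4(1-\sigma)^{r+1},\sigma\big). \]

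\begin{lemma}\label{lem-orbit}
Let $\theta_0=(-1,-1)$, and for $m\geq 0$ let
\[ \theta_{2m+1}=\psi(\theta_{2m}),\qquad \theta_{2m+2}=\phi(\theta_{2m+1}). \]
Then all these points are defined, none of them has a coordinate equal to $0$ or $1$, and the first coordinate of $\theta_{2m+1}$ is never $-1$.
\end{lemma}

\begin{proof}
Substitute $\rho=1+2u$, $\sigma=1+2v$. The two maps become
\begin{align*}
\phi(u,v)&=\Big(\frac{-u}{1+2u},\ \frac{v-2u-2u^2}{(1+2u)^2}\Big),\\
\psi(u,v)&=\big(-u-2(-2v)^{r+1},\ v\big).
\end{align*}
Let $R$ be the ring of fractions $P/Q$ with $P,Q\in\ZZ[u,v]$ and $Q\equiv 1\pmod 2$. This ring is closed under substitution, and its elements define $1$-Lipschitz functions $\ZZ_2^2\to\ZZ_2$ for the $2$-adic maximum norm. Both $\phi$ and $\psi$ have components in $R$ and are congruent to the identity modulo $2R$. Since $u=v=-1$ at $\theta_0$, every point of the sequence has rational coordinates with $\rho\equiv\sigma\equiv 3\pmod{4\ZZ_2}$. This proves the first two assertions.

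Next we show that $\theta_0$ is not periodic under $\gamma=\phi\psi$. We use the standard fact that a $p$-adic map close enough to the identity has no periodic points besides its fixed points (compare \cite{Poonen}), and include the short proof. Write $\gamma=\id+2h$ with $h\in R^2$. Then
\[ \gamma^2=\id+2h+2h\circ\gamma\equiv\id\pmod{4R}. \]
Suppose that $\theta_0$ has exact period $N>1$ under $\gamma^2$. Let $p$ be a prime factor of $N$ and put $G=\gamma^{2N/p}$. Then $G\equiv\id\pmod{4R}$ and $\delta=G(\theta_0)-\theta_0\neq 0$, the difference being taken in the coordinates $u,v$. The Lipschitz property and induction on $m$ give
\[ |G^{m+1}(\theta_0)-G^m(\theta_0)-\delta|_2\leq\tfrac14|\delta|_2. \]
Summing over $m=0,\ldots,p-1$ yields $|p\delta|_2\leq\frac14|\delta|_2$, which is false.

So if $\theta_0$ is periodic, then $\theta_4=\theta_0$, and hence $\theta_3=\phi(\theta_0)=\theta_0$. But in the coordinates $\rho,\sigma$ we have $\theta_1=(3-2^{r+3},-1)$. The second coordinate of $\theta_2$, and so of $\theta_3$, is then $-(3-2^{r+3})^{-2}\neq-1$. Thus $\theta_0$ is not periodic.

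Finally, suppose that $\rho=-1$ at $\theta_{2m+1}$. Then $\phi$ fixes this point, so $\theta_{2m+2}=\theta_{2m+1}$. Since $\psi\gamma\psi=\gamma^{-1}$ and $\psi(\theta_0)=\psi\phi(\theta_0)=\gamma^{-1}(\theta_0)$, we obtain
\[ \gamma^{m+1}(\theta_0)=\psi\gamma^m(\theta_0)=\gamma^{-m}\psi(\theta_0)=\gamma^{-m-1}(\theta_0). \]
This makes $\theta_0$ periodic, a contradiction.
\end{proof}

\section{Proofs in dimension $3$ and higher.}

We first prove Theorem~\ref{thm-3D}. Let $h=\lambda_0(V)$ and $s=h/(2n+2)$. Condition (2) of the theorem says that $2s\geq\omega$. Let $\Pi$ be the Newton polytope of $F$.

\begin{lemma}\label{lem-inscribed}
A translate of $s\Pi$ lies in $\Delta$ and meets all four facets of $\Delta$.
\end{lemma}

\begin{proof}
The linear parts of the functions $\lambda_i$ take the following values at the vertices of $\Pi$.
\[
\begin{array}{c|ccccc}
 & (0,0,0) & (1,0,0) & (0,1,0) & (0,0,1) & (1,1,1)\\ \hline
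\lambda_0 & 0 & -n & n+2 & -n & 2-n\\
\lambda_1 & 0 & 1 & 0 & 1 & 2\\
\lambda_2 & 0 & n+2 & -n & -n & 2-n\\
\lambda_3 & 0 & -1 & -1 & 1 & -1
\end{array}
\]
So on $\Pi$ the vertex $(0,1,0)$ maximizes $\lambda_0$ and minimizes $\lambda_1,\lambda_2,\lambda_3$. The tetrahedron $\Delta$ is defined by $\lambda_0\geq 0$ and
\[ \lambda_i-\frac{\lambda_i(V)}{h}\lambda_0\geq 0,\qquad i=1,2,3, \]
where $\lambda_i(V)\geq 0$ by condition (1). Translate $s\Pi$ so that its vertex $(0,s,0)$ moves to $V$. The last three inequalities then hold on the translate, with equality at $V$. The minimum of $\lambda_0$ on it is $h-s(2n+2)=0$.
\end{proof}

Let $\Gamma\subset T$ be an irreducible curve through $t_0$. Suppose first that $\Gamma\not\subset S$. The function $F$ has at most $\deg_\Pi\Gamma$ poles on the smooth projective model of $\Gamma$. It has at least $2\mult_{t_0}\Gamma$ zeros, because $F$ vanishes to order $2$ at $t_0$. By the lemma,
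\[ \deg_\Delta\Gamma\geq s\deg_\Pi\Gamma\geq 2s\mult_{t_0}\Gamma\geq\omega\mult_{t_0}\Gamma. \]
If instead $\Gamma\subset S$, then $\deg_\Delta\Gamma\geq\deg_\Theta\Gamma\geq\omega\mult_{t_0}\Gamma$ by Theorem~\ref{thm-2D}. Hence $\eps(H)\geq\omega$.

For the opposite inequality, consider the vectors
\[ m'=\frac{B-A}{n-1}=(-1,0,1),\qquad m''=C-A=(1,n,n+1). \]
Their cross product $(-n,n+2,-n)$ is the linear part of $\lambda_0$, and it is primitive because $n$ is odd. Therefore
\[ H^3=6\operatorname{Vol}(\Delta)=(n-1)h=2s\omega^2. \]
By Lemma~\ref{lem-inscribed}, the class of $\tilde S$ is $s^{-1}H-2E$. For real $t,t'$ it follows that
\begin{equation}\label{eq-int}
(H-tE)\cdot(H-t'E)\cdot\tilde S=2(\omega^2-tt').
\end{equation}
This is nonnegative for $t=t'=\eps(H)$, so $\eps(H)=\omega$.

A prime divisor $G$ on $X$ other than $E$ and $\tilde S$ has class a positive multiple of $H-tE$ for some $t\geq 0$. The $1$-cycle $G\cdot\tilde S$ is effective, so \eqref{eq-int} with $t'=\omega$ gives $t\leq\omega$. Thus $G$ is nef. As $2s\geq\omega$, the nef cone lies in the cone spanned by $E$ and $\tilde S$. This completes the proof of Theorem~\ref{thm-3D}.

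We turn to Theorem~\ref{thm-proj}. Tilt two facets of $\Delta_0$ inward by setting
\[ \mu_1=\frac{e\lambda_1-j\lambda_0}{n+2},\qquad \mu_2=\frac{f\lambda_2-\lambda_0}{2n+2},\qquad \mu_3=\lambda_3. \]
The linear parts of these functions are the primitive vectors
\[ (i,-j,i),\qquad \big((n+2)v+1,-nv-1,-nv\big),\qquad (-1,-1,1), \]
and substituting the values of $a,b,c,d$ gives
\begin{equation}\label{eq-weights}
a\lambda_0+b\mu_1+c\mu_2+d\mu_3=2(n-1)d.
\end{equation}
The inequalities $\lambda_0,\mu_1,\mu_2,\mu_3\geq 0$ thus define a tetrahedron $\Delta\subset\Delta_0$ with base $\Theta$. Its apex has height $2(n-1)d/a$. Condition (2) of Theorem~\ref{thm-proj} says exactly that this height is at least $(n+1)\omega$. So $\eps(H)=\omega$ by Theorem~\ref{thm-3D}.

We check that the four facet normals generate the lattice. The vectors $m',m''$ form a basis of the lattice parallel to $\Theta$, since their cross product is primitive. Evaluation on $m',m''$ therefore identifies the dual lattice, modulo the linear part of $\lambda_0$, with $\ZZ^2$. The linear parts of $\mu_1,\mu_2,\mu_3$ are sent to
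\[ (0,e),\qquad \big(-f,-(n-1)f\big),\qquad (2,0). \]
Up to sign, the $2\times 2$ minors of these vectors are $ef$, $2e$ and $2(n-1)f$. They have no common factor, because $f$ is odd, $n-1$ is even and $\gcd(e,(n-1)f)=1$. Hence the normals generate the lattice. By \eqref{eq-weights}, $X_\Delta=\PP(a,b,c,d)$ and $H=\cO(2(n-1)d)$, which proves Theorem~\ref{thm-proj}.

Next we prove Corollary~\ref{cor-fields}. Let the field be $\QQ(\sqrt D)$, with $D>1$ squarefree. Choose positive integers with $x^2-Dy^2=1$ and put $n=2x^2-1$. Then $n\geq 3$ is odd and $\omega=2xy\sqrt D$. Take $j=1$. As $i$ and $v$ tend to infinity, the tetrahedron constructed above tends to $\Delta_0$. By \eqref{eq-height}, condition (2) of Theorem~\ref{thm-proj} holds for all large $i$ and $v$. For each $v$, condition (1) holds for infinitely many $i$, because $e=(n+2)i-n$ and $\gcd(n,n+2)=1$. This settles the case $N=3$.

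For $N>3$ we add small weights, a device also used by He \cite{He}. Consider $\PP(a,b,c,d,c,\ldots,c)$ with coordinates $x_0,\ldots,x_N$. The forms $x_m-x_2$, $m\geq 4$, have degree $c$ and cut out a copy of $\PP(a,b,c,d)$ through the identity of the torus. A curve through the identity that is not contained in this copy has degree at least $1/c$ times its multiplicity there. Since $f\geq 9$,
\[ \frac{\omega}{2(n-1)d}=\frac1c\cdot\frac{\omega}{(n-1)f}<\frac1c. \]
Hence the two spaces have the same Seshadri constant.

Finally, we prove Corollary~\ref{cor-reg}. The finite morphism
\[ \PP^3\to\PP(a,b,c,d),\qquad (x_0:x_1:x_2:x_3)\mapsto(x_0^a:x_1^b:x_2^c:x_3^d), \]
pulls the class $\cO(1)$ back to $\cO(1)$ and is \'etale over $t_0$. The fiber over $t_0$ is the set defined by $I$. Let $\cI$ be its ideal sheaf, $E'$ the exceptional divisor of its blowup, and $H'$ the hyperplane class. The induced map of blowups is finite and surjective, so $tH'-E'$ is nef exactly when $t\geq 2(n-1)d/\omega$. By a theorem of Cutkosky, Ein and Lazarsfeld \cite{CEL}, the least $t$ for which $tH'-E'$ is nef equals $\lim_m\reg(\cI^m)/m$. The corollary follows because $I^{(m)}$ is the saturated ideal of $\cI^m$.

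\end{document}
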